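\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\setlist[enumerate,1]{leftmargin=1.1cm,label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\U}{\mathsf{U}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\IH}{\mathcal{I}_H}
\newcommand{\IHo}{\mathcal{I}_{H,1}}
\newcommand{\Div}{\mathscr{D}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cf}{\mathbf{1}}
\newcommand{\ob}{\overline{\beta}}
\newcommand{\wh}{\widehat}
\newcommand{\TV}{\mathrm{TV}}
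\newcommand{\BESQ}{\mathtt{BESQ}}
\newcommand{\PD}{\mathtt{PD}}
\newcommand{\PDIP}{\mathtt{PDIP}}
\newcommand{\SSIP}{\mathtt{SSIP}}
\newcommand{\Bet}{\mathtt{Beta}}
\newcommand{\Dir}{\mathtt{Dirichlet}}

\begin{document}

\title[Interval partition diffusions: skew product and scaling limits]
{Poisson--Dirichlet interval partition diffusions:\\
skew product, transition kernel, and scaling limits\\ of restaurants and trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Forman, Pal, Rizzolo and Winkel obtained stationary diffusions on interval partitions by de-Poissonizing self-similar ones, and conjectured that the de-Poissonized process is independent of the total mass. We prove this for the whole three-parameter family and for every initial state. We find the transition kernel of the de-Poissonized process, its exact rate of convergence in total variation, and all parameters for which it is reversible. We also show that it is the scaling limit of an ordered Chinese restaurant with reseating, in a metric that records numbers of tables. The same argument proves that Aldous's chain on binary trees converges as a process in the Gromov--Hausdorff--Prokhorov topology, and it constructs the corresponding limits for stable trees and all alpha-gamma trees.
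\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We use interval partitions in the form adopted by Forman, Pal, Rizzolo and Winkel \cite{FPRW16}.

\begin{definition}
An \emph{interval partition} of mass $M\ge0$ is a family $\beta$ of pairwise disjoint open intervals $B\subset[0,M]$, its \emph{blocks}, whose lengths $|B|$ add up to $\|\beta\|:=M$. The set $\IH$ of interval partitions carries the Hausdorff distance $d_H$ between the complements $[0,\|\beta\|]\setminus\bigcup_{B\in\beta}B$. Its unit-mass part is $\IHo$. For $\alpha\in(0,1)$, the \emph{diversity} of $\beta$ up to $s\in[0,\infty]$ is the following limit, if it exists:
\[
 \Div_\beta(s):=\Gamma(1-\alpha)\lim_{h\downarrow0}h^\alpha\,\#\{(a,b)\in\beta\colon b-a>h,\ b\le s\}.
\]
\end{definition}

In \cite{FPRW16}, two self-similar processes $(\beta^y,\,y\ge0)$, the type-1 and type-0 evolutions, are built from a stable process with marked jumps. Their \emph{de-Poissonizations} are
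\begin{equation}\label{eq:dePois}
 \ob^u:=\beta^{\rho(u)}/\|\beta^{\rho(u)}\|,\qquad
 \rho(u):=\inf\Big\{y\ge0\colon\int_0^y\|\beta^z\|^{-1}dz>u\Big\},\qquad u\ge0.
\end{equation}
By \cite[Theorem 1.6]{FPRW16}, these are diffusions with stationary laws $\PDIP(\frac12,0)$ and $\PDIP(\frac12,\frac12)$. Two strengthenings of that theorem are proposed there: that the second diffusion is reversible (Conjecture~1), and that both are independent of the total mass process (Conjecture~2). The construction and the stationarity theorem have since been extended to one \cite{FPRW21}, two \cite{FRSW} and three parameters \cite{SW1,SW2}. We work with the largest family, so we fix
\[
 \alpha\in(0,1),\qquad\theta_1,\theta_2\ge0,\qquad\theta:=\theta_1+\theta_2-\alpha>-\alpha .
\]

View a composition $\sigma=(\sigma_1,\ldots,\sigma_k)$ of $n$ as a row of tables seating $n$ customers, and also as an interval partition of mass $n$. The \emph{down step} $\D$ removes a uniform customer, and her table if it becomes empty. The \emph{up step} $\U$ adds a customer. She joins table $i$ with weight $\sigma_i-\alpha$, or opens a table in one of the $k+1$ gaps, whose weights from left to right are $\theta_1,\alpha,\ldots,\alpha,\theta_2$. The weights add up to $n+\theta$. The \emph{Poissonized restaurant} with $n\ge1$ customers steps up at rate $n+\theta$ and down at rate $n$; when empty, it gains a customer at rate $\max\{\theta,0\}$. The following result of Shi and Winkel \cite[Section 2]{SW2} is all that we use about the self-similar evolutions.

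\begin{enumerate}[label=(SW)]
\item If $C^N$ are Poissonized restaurants and $C^N(0)/N\to\beta$ in $(\IH,d_H)$, then $(C^N(2Ny)/N,\,y\ge0)$ converges in distribution in Skorokhod space to the $\SSIP^{(\alpha)}(\theta_1,\theta_2)$-evolution started from $\beta$. This is a path-continuous Hunt process whose total mass is a squared Bessel process $\BESQ(2\theta)$, absorbed at $0$ if $\theta\le0$.
\end{enumerate}
The family of \cite{FRSW} has $\theta_2=\alpha$. The type-1 and type-0 evolutions have $(\alpha,\theta_1,\theta_2)=(\frac12,0,\frac12)$ and $(\frac12,\frac12,\frac12)$, respectively.

Our transition kernel has three ingredients. First, let $(R_t,\,t>0)$ be the death process that enters from $\infty$ and jumps from $n$ to $n-1$ at rate
\begin{equation}\label{eq:lambda}
 \lambda_n:=n(n-1+\theta)\quad\text{for }n\ge2,\qquad\lambda_1:=0.
\end{equation}
Second, for $\beta\in\IHo$, let $\Lambda_n(\beta,\cdot)$ be the law of the composition obtained by throwing $n$ independent uniform points on $[0,1]$ and listing the non-zero block counts from left to right. Third, let $Q_n(\sigma,\cdot)$ be the law of $\lim_{N}G_N/N$, where $G_n=\sigma$ and $(G_N)$ makes up steps only. The law $\pi:=Q_1((1),\cdot)$ is the Poisson--Dirichlet interval partition $\PDIP^{(\alpha)}(\theta_1,\theta_2)$ of \cite{SW2}. By P\'olya's urn theorem, $Q_n(\sigma,\cdot)$ splits $[0,1]$ in proportions
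\[
 \Dir(\theta_1,\ \sigma_1-\alpha,\ \alpha,\ \sigma_2-\alpha,\ \ldots,\ \alpha,\ \sigma_k-\alpha,\ \theta_2).
\]
The even-numbered parts are blocks. The others contain independent scaled copies of $\PDIP^{(\alpha)}(\theta_1,\alpha)$ on the far left, $\PDIP^{(\alpha)}(\alpha,\theta_2)$ on the far right and $\PDIP^{(\alpha)}(\alpha,\alpha)$ in between. Set
\begin{equation}\label{eq:kernel}
 P_t(\beta,\cdot):=\sum_{n\ge1}\PP(R_t=n)\sum_{\sigma}\Lambda_n(\beta,\sigma)\,Q_n(\sigma,\cdot),\qquad t>0,
\end{equation}
and write $\|\mu\|_\TV:=\sup_A|\mu(A)|$.

\begin{theorem}\label{thm:main}
Let $(\beta^y,\,y\ge0)$ be an $\SSIP^{(\alpha)}(\theta_1,\theta_2)$-evolution started from any fixed state in $\IH\setminus\{\emptyset\}$, and let $(\ob^u,\,u\ge0)$ be its de-Poissonization.
\begin{enumerate}
\item The processes $(\|\beta^y\|,\,y\ge0)$ and $(\ob^u,\,u\ge0)$ are independent.
\item The process $(\ob^u,\,u\ge0)$ is Markov with transition kernels $P_{2u}$.
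\item These kernels are reversible with respect to $\pi$ if and only if $\theta_1=\theta_2=\alpha$.
\item The law $\pi$ is the only stationary law, and for all $t>0$,
\begin{equation}\label{eq:TV}
 \sup_\beta\|P_t(\beta,\cdot)-\pi\|_\TV\le\tfrac12(2+\theta)(3+\theta)\,e^{-2(1+\theta)t}.
\end{equation}
The rate is exact: for a constant $c>0$, uniformly in $\beta\in\IHo$,
\[
 \lim_{t\to\infty}e^{2(1+\theta)t}\,\|P_t(\beta,\cdot)-\pi\|_\TV
 =c\,\Big|\sum\nolimits_{B\in\beta}|B|^2-\frac{1-\alpha}{1+\theta}\Big|.
\]
\end{enumerate}
\end{theorem}

In particular, both conjectures of \cite{FPRW16} hold. Part (i), which is also conjectured in \cite{FPRW21} for the processes treated there, has finite-dimensional predecessors due to Warren and Yor \cite{WY} and Pal \cite{Pal}; see \cite{EM} for superprocesses. Formula \eqref{eq:kernel} is modelled on the Fleming--Viot transition function of Ethier and Griffiths \cite{EG}. For Petrov's diffusion of ranked masses \cite{Petrov}, the counterparts of \eqref{eq:kernel} and \eqref{eq:TV} are in \cite{Zhou,GRSZ}. For $\theta_2=\alpha$, the generator of $(\ob^u)$ was identified in \cite{FRSW} with that found by Rivera-Lopez and Rizzolo \cite{RR}. The ``if'' half of (iii) can be read from this identification and the discrete detailed balance noted in \cite{SW2}; our contribution to (iii) is the converse.

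\subsection{Counting tables in the restaurant with reseating}

The \emph{down-up chain} $(X^N_j,\,j\ge0)$ has $N$ customers, and each of its moves is a down step followed by an up step. The limit theorems for ordered restaurants in \cite{RR,SW2} hold in $d_H$, which does not see the number of tables. The metric of \cite{FPRW16} is stronger, because it also compares diversities.

Following \cite[Appendix A]{FPRW16}, let $\cJ_1$ be the set of pairs $(\beta,f)$ with $\beta\in\IHo$ and $f\colon[0,\infty]\to[0,\infty)$ non-decreasing, right-continuous, and constant on each block and on $[1,\infty]$. Consider an order-preserving matching $(B_i,B_i')$ of finitely many blocks of $(\beta,f)$ and $(\beta',f')$. Its \emph{distortion} is the largest of
\[
 \max_i|f(B_i)-f'(B_i')|,\quad|f(\infty)-f'(\infty)|,\quad
 \sum_i\big||B_i|-|B_i'|\big|+1-\min\Big\{\sum_i|B_i|,\sum_i|B_i'|\Big\}.
\]
The infimum of the distortions is a complete separable metric $d_\cJ$ on $\cJ_1$, and $d_H\le3d_\cJ$ \cite[Appendix A]{FPRW16}. When $f$ and $f'$ are diversities, this is the metric in which the diffusions of \cite{FPRW16} are continuous. We embed a composition $\sigma$ of $n$ as
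\[
 \iota(\sigma):=(\sigma/n,f_\sigma),\qquad f_\sigma(s):=n^{-\alpha}\#\{i\colon\sigma_1+\cdots+\sigma_i\le ns\}.
\]

\begin{theorem}\label{thm:CRP}
Suppose that $X_0^N/N\to\beta\in\IHo$ in $d_H$, and start $(\ob^u)$ from $\beta$. Almost surely, $\ob^u$ has a diversity for all $u>0$, and $u\mapsto(\ob^u,\Div_{\ob^u})$ is locally H\"older in $d_\cJ$ on $(0,\infty)$. For every $\varepsilon>0$,
\[
 \big(\iota(X^N_{\lfloor N^2t\rfloor}),\,t\ge\varepsilon\big)\longrightarrow
 \big((\ob^{t/2},\Div_{\ob^{t/2}}),\,t\ge\varepsilon\big)
\]
in distribution in the Skorokhod space over $(\cJ_1,d_\cJ)$. If instead the chains are stationary and $\ob^0\sim\pi$, then the convergence holds with $\varepsilon=0$.
\end{theorem}

Continuity of the diversity is known for $\theta_2=\alpha$ \cite{FPRW16,FPRW21,FRSW} and is announced for three parameters in \cite{SW1}. The proof given here does not use L\'evy processes.

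\subsection{Bigger picture: Aldous's chain and its multifurcating relatives}

Consider unlabelled rooted trees with $n$ leaves. The root has one child and is not a leaf, and every other non-leaf vertex is a \emph{branch point} with at least two children. Fix $0<\gamma\le\alpha<1$. The alpha-gamma rule of Chen, Ford and Winkel \cite{CFW} gives weight $1-\alpha$ to each edge ending in a leaf, $\gamma$ to each other edge, and $(k-1)\alpha-\gamma$ to each branch point with $k$ children. The total is $n-\alpha$. An up step picks one of these \emph{sites} in proportion to its weight and attaches a new leaf there, first subdividing the site if it is an edge. A down step deletes a uniform leaf, and suppresses its parent if only one child remains. If $\gamma=\alpha$ we allow only binary trees. For $\alpha=\gamma=\frac12$, the down-up chain is the rooted version of Aldous's chain \cite{Aldous}, with labels forgotten.

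For a tree $x$ with $n$ leaves, let $\iota(x)$ be the rooted real tree with edge lengths $n^{-\gamma}$ and the uniform probability measure on the leaves. It is a point of the space $\mathbb{T}$ of compact rooted real trees with a probability measure, under the Gromov--Hausdorff--Prokhorov (GHP) metric.

\begin{theorem}\label{thm:trees}
Let $0<\gamma\le\alpha<1$ and let $X^N$ be the down-up chain on trees with $N$ leaves.
\begin{enumerate}
\item If the chains are stationary, then $(\iota(X^N_{\lfloor N^2t\rfloor}),\,t\ge0)$ converges in distribution in the Skorokhod space over $\mathbb{T}$. The limit is a stationary Markov process with locally H\"older paths. It is reversible if $\gamma=1-\alpha$.
\item Suppose only that, for each $n$, the shape spanned by $n$ uniform leaves of $X_0^N$ converges in law. Then the same processes converge on $[\varepsilon,\infty)$, for every $\varepsilon>0$, to a continuous Markov process with the same transition kernels.
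\end{enumerate}
The kernels have the form \eqref{eq:kernel} with $\theta=-\alpha$, where $\Lambda_n$ now samples a tree shape and $Q_n$ grows it by up steps. They satisfy \eqref{eq:TV}, with $\pi$ the stationary law in \textup{(i)}.
\end{theorem}

Any sequence of initial trees has a subsequence as in (ii). Time $0$ has to be excluded there and in Theorem \ref{thm:CRP}: the points $\iota(X_0^N)$ diverge if $X_0^N$ is a caterpillar, or a row of $N$ singletons.

Aldous conjectured that his chain has a diffusive limit on continuum trees. L\"ohr, Mytnik and Winter \cite{LMW} proved convergence in a space of algebraic trees, which have no metric; see also \cite{NW,Gambelin}. Forman, Pal, Rizzolo and Winkel \cite{FPRW23} constructed the Aldous diffusion in $\mathbb{T}$ and showed that it is the limit, in finite-dimensional distributions, of the stationary chain run on a Poisson clock. Full convergence is listed as open in \cite[Section 1.2]{SW2}. Theorem \ref{thm:trees} supplies it. Indeed, convergence to a continuous limit is unaffected by the Poisson clock, so for $\alpha=\gamma=\frac12$ our limit is the process of \cite{FPRW23}, up to constant scalings of distance and time. That process is not strong Markov \cite{FPRW23}, so only the simple Markov property can be asserted.

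For $\gamma=1-\alpha$, the stationary law is that of a multiple of the stable tree of index $1/\alpha$ \cite{CFW,CH}. Thus Theorem \ref{thm:trees} also constructs the stable and alpha-gamma analogues of the Aldous diffusion that are proposed in \cite{SW2,Sorensen}.

The algebra in our proofs is known. It is a commutation relation between up and down steps, studied by Fulman \cite{Fulman} and by F\'eray and Rivera-Lopez \cite{FR}. The latter derive intertwinings, spectra, separation distances and ergodic Feller limits in topologies that make sampling probabilities continuous, including for two-parameter compositions and for Aldous's chain. See also \cite{FPRW20} for intertwinings of that chain and \cite{FT} for its mixing time. Table counts and tree distances are not continuous in those topologies. The step that reaches them is Lemma \ref{lem:increment}, which turns any polynomial rate of convergence for the chain of up steps into Kolmogorov's criterion for the down-up chain.

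\tableofcontents

\section{Ingredients: intertwined down-up chains}\label{sec:general}

In this section $\theta>-1$ is arbitrary and $\lambda_n$ is given by \eqref{eq:lambda}. Let $\cS_n$, $n\ge1$, be finite sets, with $\cS_1$ a single point. Let $\U$ and $\D$ be stochastic kernels from $\cS_n$ to $\cS_{n+1}$ and from $\cS_{n+1}$ to $\cS_n$, for each $n$. Products are read from left to right, so the down-up chain $X^N$ on $\cS_N$ has kernel $\D\U$. The \emph{growth chain} $(G_n,\,n\ge1)$ starts in $\cS_1$ and has kernel $\U$; let $M_n$ be the law of $G_n$. We write $\|\cdot\|_p$ for the $L^p$-norm. Constants $C$ may depend on $p$ and the model, and may change between lines.

\subsection{Commutation and the death process}

Set $A_1:=0$ and $A_n:=\lambda_n(\D\U-I)$ on $\cS_n$, $n\ge2$. We assume that
\begin{equation}\label{eq:C}
 \lambda_{n+1}(\U\D-I)=A_n\qquad\text{on }\cS_n,\ n\ge1.
\end{equation}
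This is trivial for $n=1$. In our examples an element $x\in\cS_n$ consists of $n$ items, $\D$ deletes a uniform item, and $\U$ adds one according to weights of total $n+\theta$. It then suffices to check, for $n\ge2$ and each item $i$ of $x$, the following identity of unnormalized weight measures on $\cS_n$:
\begin{equation}\label{eq:local}
 (\text{add an item, then delete }i)=(\text{delete }i,\text{ then add an item})+\delta_x .
\end{equation}
Indeed, summing over $i$ and including the deletion of the new item gives $\lambda_{n+1}\U\D=\lambda_n\D\U+(2n+\theta)I$, and $2n+\theta=\lambda_{n+1}-\lambda_n$.

For $N\ge2$, let $(R^N_j,\,j\ge0)$ start from $N$ and, at each step, move from $n$ to $n-1$ with probability $\lambda_n/\lambda_N$ and otherwise stay put.

\begin{lemma}\label{lem:algebra}
For $m\le N$, $N\ge2$ and $j\ge0$, with $\D\U$ acting on $\cS_N$,
\begin{gather}
 (\D\U)^j\D^{N-m}=\D^{N-m}(I+A_m/\lambda_N)^j,\qquad
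 \U^{N-m}(\D\U)^j=(I+A_m/\lambda_N)^j\U^{N-m},\label{eq:intertwine}\\
 (\D\U)^j=\sum_{n=1}^N\PP(R^N_j=n)\,\D^{N-n}\U^{N-n}.\label{eq:mixture}
\end{gather}
The law $M_N$ is the unique stationary law of $X^N$, and $M_N\D=M_{N-1}$. If $j/N^2\to t>0$, then $R^N_j\to R_t$ in total variation.
\end{lemma}

\begin{proof}
By \eqref{eq:C}, $A_{n+1}\D=\lambda_{n+1}\D(\U\D-I)=\D A_n$, and likewise $\U A_{n+1}=A_n\U$. Since $\D\U=I+A_N/\lambda_N$, this gives \eqref{eq:intertwine}. For $K_n:=\D^{N-n}\U^{N-n}$ it also gives
\[
 A_NK_n=\D^{N-n}A_n\U^{N-n}=\lambda_n(K_{n-1}-K_n),
\]
which is read as $0$ if $n=1$. As $K_N=I$, \eqref{eq:mixture} follows by induction on $j$. Next, $M_nA_n=M_1A_1\U^{n-1}=0$. This proves stationarity and, by \eqref{eq:C}, that $M_{n+1}\D=M_n$. Uniqueness follows on letting $j\to\infty$ in \eqref{eq:mixture}.

The time taken by $R^N$ to reach $n$, divided by $\lambda_N\sim N^2$, is a sum of independent scaled geometric variables with means $1/\lambda_i$, $n<i\le N$. These means are summable, so the sum converges in law to the time taken by $R$ to reach $n$. The latter has no atoms. Hence $\PP(R^N_j\le n)\to\PP(R_t\le n)$ for all $n$, and Scheff\'e's lemma applies.
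\end{proof}

\subsection{From growth estimates to scaling limits}

Let $\iota$ map $\bigcup_n\cS_n$ into a complete separable metric space $(E,d)$. We abbreviate $d(\iota(x),\iota(x'))$ to $d(x,x')$ and make three assumptions.

\begin{enumerate}[label=(G\arabic*)]
\item $M_n(x)>0$ for all $n$ and $x\in\cS_n$.
\item There is $\kappa>0$ such that, for every $p<\infty$, we have $\|d(G_n,G_N)\|_p\le Cn^{-\kappa}$ whenever $n\le N\le2n$. Also, $d(x,x')\le Cn^{-\kappa}$ whenever $x,x'\in\cS_n$ and $\D\U(x,x')>0$.
\end{enumerate}
Summing over dyadic scales extends the first bound in (G2) to all $N\ge n$. By completeness and the Borel--Cantelli lemma, $\iota(G_n)$ converges a.s.\ to a limit $G_\infty$.
\begin{enumerate}[label=(G\arabic*),start=3]
\item There are a Borel set $E_0$ that a.s.\ contains $G_\infty$, and kernels $\Lambda_m$ from $E_0$ to $\cS_m$ with $\Lambda_{m+1}\D=\Lambda_m$, such that $\D^{N-m}(G_N,\cdot)\to\Lambda_m(G_\infty,\cdot)$ in probability for each $m$.
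\end{enumerate}
Let $\wh\pi$ be the law of $G_\infty$ and $\wh Q_n(x,\cdot)$ its conditional law given $G_n=x$. On $E_0$, define
\[
 \wh P_t:=\sum_{n\ge1}\PP(R_t=n)\,\Lambda_n\wh Q_n .
\]

\begin{lemma}[Increments of the stationary chain]\label{lem:increment}
If $X^N_0\sim M_N$, then for every $p<\infty$,
\[
 \|d(X^N_0,X^N_j)\|_p\le C\,(j/N^2)^{\kappa/2}\qquad\text{for all }N\ge2,\ j\ge1.
\]
\end{lemma}

\begin{proof}
Let $m\le N$ be maximal with $j\lambda_m\le\lambda_N$; it exists as $\lambda_1=0$. Then $\lambda_{m+1}>\lambda_N/j$, also when $m=N$, so $1/m\le C(j/N^2)^{1/2}$. Start the chain from $X_0^N=G_N$. By (G2), $\|d(G_m,X^N_0)\|_p\le Cm^{-\kappa}$.

By the second identity in \eqref{eq:intertwine}, $(G_m,X^N_j)$ has the same law as $(G_m,Y)$, with $Y$ built in two stages. Apply to $G_m$ an independent $\mathtt{Binomial}(j,\lambda_m/\lambda_N)$ number $J$ of down-up moves to get $G'\in\cS_m$; then apply $N-m$ up steps to get $Y$. Since $M_m$ is stationary, $(G',Y)$ is distributed as $(G_m,G_N)$. Since $\EE J\le1$, we have $\|J\|_p\le C$. Using both parts of (G2),
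\[
 \|d(G_m,X^N_j)\|_p\le\|d(G_m,G')\|_p+\|d(G',Y)\|_p\le Cm^{-\kappa}.
\]
The triangle inequality completes the proof.
\end{proof}

\begin{theorem}\label{thm:general}
Assume \eqref{eq:C} and \textup{(G1)--(G3)}. Let $X^N_0\sim\mu_N$, where $\mu_N\D^{N-n}\to\nu_n$ for each $n$.
\begin{enumerate}
\item For every $\varepsilon>0$, $(\iota(X^N_{\lfloor N^2t\rfloor}),\,t\ge\varepsilon)$ converges in distribution in Skorokhod space. The limit is a Markov process with locally H\"older paths and transition semigroup $(\wh P_t)$. Its law at time $t$ is $\sum_n\PP(R_t=n)\nu_n\wh Q_n$, which is absolutely continuous with respect to $\wh\pi$.
\item If $\mu_N=M_N$, this holds with $\varepsilon=0$, and the limit is stationary with law $\wh\pi$.
\item We have $\wh P_t\Lambda_m=\Lambda_me^{tA_m}$ and
$\|\wh P_t(\xi,\cdot)-\wh\pi\|_\TV\le\frac12(2+\theta)(3+\theta)e^{-\lambda_2t}$ for all $\xi\in E_0$.
\end{enumerate}
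\end{theorem}

\begin{proof}
\emph{Step 1: finite-dimensional distributions.} Take $0=t_0<t_1<\cdots<t_k$, set $j_i:=\lfloor N^2t_i\rfloor$, and let $F_1,\ldots,F_k$ be bounded and continuous on $E$. We regard $F_i$, or $F_i\circ\iota$, as a multiplication operator. By \eqref{eq:mixture}, with $n_{k+1}:=1$,
\[
 \EE\prod_{i=1}^kF_i(\iota(X^N_{j_i}))
 =\sum_{n_1,\ldots,n_k}\ \prod_{i=1}^k\PP(R^N_{j_i-j_{i-1}}=n_i)\cdot
 \mu_N\D^{N-n_1}\prod_{i=1}^k\big(\U^{N-n_i}F_i\,\D^{N-n_{i+1}}\big).
\]
The size of the matrix $\U^{N-n}F\,\D^{N-n'}$ does not depend on $N$. Its $(x,x')$ entry is
\[
 \EE\big[F(\iota(G_N))\,\D^{N-n'}(G_N,x')\,\big|\,G_n=x\big],
\]
which tends to $(\wh Q_nF\Lambda_{n'})(x,x')$ by (G1) and (G3). The matrix products are bounded by $\prod_i\sup|F_i|$, and the mixing weights converge in $\ell^1$ by Lemma \ref{lem:algebra}. So the finite-dimensional distributions converge to those claimed. Taking $\mu_N=\Lambda_N(\xi,\cdot)$, $k=2$ and $F_1=1$ shows that $(\wh P_t)$ is a semigroup. If $\mu_N=M_N=M_1\U^{N-1}$, the same computation allows an extra factor at time $0$.

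\emph{Step 2: tightness in stationarity.} Fix $T\ge1\ge\delta$ and $p>2/\kappa$. Let $w_N(\delta)$ be the maximum of $d(X^N_i,X^N_{i'})$ over $i,i'\le TN^2$ with $|i-i'|\le\delta N^2$. An integer interval can be split into dyadic intervals $[k2^l,(k+1)2^l]$, at most two of each length. Lemma \ref{lem:increment} therefore gives
\[
 \|w_N(\delta)\|_p\le C\sum_{l\ge0\colon2^l\le\delta N^2}(TN^2/2^l)^{1/p}(2^l/N^2)^{\kappa/2}
 \le CT^{1/p}\delta^{\kappa/2-1/p}.
\]
With Step 1, this yields convergence in Skorokhod space to a continuous limit \cite[Theorems 3.7.2, 3.7.8 and 3.10.2]{EK}. The limit inherits the bound of Lemma \ref{lem:increment}, so it is locally H\"older by Kolmogorov's criterion.

\emph{Step 3: other initial laws.} Fix $n_0$ and let $c:=\min\{M_n(x)\colon n\le n_0,\,x\in\cS_n\}>0$. For such $n$ and $x$ we have $\U^{N-n}(x,\cdot)\le M_N/c$. Put $j:=\lfloor N^2\varepsilon\rfloor$. By \eqref{eq:mixture}, an event for $(X^N_{j+i},\,i\ge0)$ has probability at most $\PP(R^N_j>n_0)$ plus $1/c$ times its stationary probability. Apply this to the modulus in Step 2, and let $N\to\infty$, then $\delta\to0$, then $n_0\to\infty$. This gives convergence on $[\varepsilon,\infty)$. Since $\wh Q_n(x,\cdot)\le\wh\pi/M_n(x)$, the limit law at time $\varepsilon$ is absolutely continuous with respect to $\wh\pi$. By the Markov property, almost sure properties of the stationary path hold on $[\varepsilon,\infty)$.

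\emph{Step 4: part} (iii). Multiply the first identity in \eqref{eq:intertwine} on the left by $\Lambda_N$ and use \eqref{eq:mixture}:
\[
 \sum_n\PP(R^N_j=n)\,\Lambda_n\U^{N-n}\D^{N-m}=\Lambda_m(I+A_m/\lambda_N)^j.
\]
Letting $j/N^2\to t$ gives $\wh P_t\Lambda_m=\Lambda_me^{tA_m}$. Let $\tau$ be the time at which $R$ reaches $2$. Since $\lambda_n-\lambda_2=(n-2)(n+1+\theta)$,
\begin{equation}\label{eq:ctheta}
 c_\theta:=\EE e^{\lambda_2\tau}=\prod_{n\ge3}\frac{n(n-1+\theta)}{(n-2)(n+1+\theta)}=\tfrac12(2+\theta)(3+\theta).
\end{equation}
As $\Lambda_1\wh Q_1=\wh\pi$, the total variation distance is at most $\PP(R_t\ge2)\le\EE e^{-\lambda_2(t-\tau)}=c_\theta e^{-\lambda_2t}$.
\end{proof}

\begin{lemma}\label{lem:reversible}
If the conditional law of $G_{N-1}$ given $G_N$ is $\D(G_N,\cdot)$ for all $N$, then the stationary limit in Theorem \ref{thm:general} is reversible.
\end{lemma}

\begin{proof}
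In stationarity, $(X_0^N,X_1^N)$ is then distributed as a pair of conditionally independent up steps from $G_{N-1}$. So $X^N$ is reversible, and this passes to the limit.
\end{proof}

\subsection{An urn estimate}

All our verifications of (G2) rest on the following standard martingale computation.

\begin{lemma}\label{lem:urn}
Let $c\in(0,1]$. Call a non-negative process $(W_m,\,m\ge n)$, adapted to $(\cF_m)$, a \emph{$c$-urn} if $W_{m+1}-W_m\in\{0,c\}$ and $\PP(W_{m+1}>W_m\mid\cF_m)=W_m/(m+\theta)$. For a $c$-urn and $p\ge2$, conditionally given $\cF_n$:
\begin{enumerate}
\item $\|W_N\|_p\le C(1+W_n)(N/n)^c$ for all $N\ge n$;
\item $\|W_N-(N/n)^cW_n\|_p\le C(1+W_n)^{1/2}$ for $n\le N\le2n$;
\item if $W_n>0$, then the variables $N^c/W_N$, $N\ge n$, are tight.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_m:=W_m/c$ and $(x)_r:=x(x+1)\cdots(x+r-1)$. Then
\[
 \EE[(x_{m+1})_r\mid\cF_m]=(x_m)_r\big(1+rc/(m+\theta)\big),
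\]
and (i) follows with an integer $r\ge p$. By the case $r=1$, $W_m/b_m$ is a martingale, where $b_m:=\prod_{i=n}^{m-1}(1+c/(i+\theta))\ge1$. Its squared increment is at most $W_{m+1}-W_m+W_m/(m+\theta)$. Hence its quadratic variation up to $N\le2n$ is at most $CW_N$. Burkholder's inequality and (i) give $\|W_N-b_NW_n\|_p\le C(1+W_n)^{1/2}$. This implies (ii), because $|b_N-(N/n)^c|\le C/n$ and $W_n\le n+\theta$.

If $W_n>0$, then $x_m\to\infty$ a.s., as the jump probabilities have infinite sum. Once $x_m>1$,
\[
 \EE[(x_{m+1}-1)^{-1}\mid\cF_m]=(x_m-1)^{-1}\big(1-c/(m+\theta)\big).
\]
From then on, $N^c/(x_N-1)$ has bounded conditional mean. This proves (iii).
\end{proof}

\section{Ordered restaurants: the scaling limit and its diversity}\label{sec:CRP}

In this section and the next, $\cS_n$ is the set of compositions of $n$, with $\U$, $\D$, $\iota$ and $\Lambda_n$ as in the introduction. We take $E=E_0=\cJ_1$ and $\Lambda_n((\beta,f),\cdot):=\Lambda_n(\beta,\cdot)$.

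The map $\beta\mapsto\Lambda_m(\beta,\sigma)$ is $d_H$-continuous on $\IHo$. Indeed, the sample points lie a.s.\ in open blocks, and whether two such points share a block is then stable under small perturbations of $\beta$. Comparing sampling with and without replacement gives
\begin{equation}\label{eq:sampling}
 \|\D^{n-m}(\sigma,\cdot)-\Lambda_m(\sigma/n,\cdot)\|_\TV\le m^2/n\qquad\text{for }\sigma\in\cS_n,\ n\ge m.
\end{equation}

\subsection{Commutation and growth}

\begin{proposition}\label{prop:CRP}
The ordered restaurant satisfies \eqref{eq:C} and \textup{(G1)--(G3)}.
\end{proposition}

\begin{proof}
We check \eqref{eq:local}. If customer $i$ is not alone, deleting her lowers the weight of her table by $1$, and adding at that table restores $x$ in either order. If she is alone, let $\eta,\eta'$ be the weights of the adjacent gaps. Her table and these gaps have total weight $\eta+(1-\alpha)+\eta'$. Deleting her merges them into one gap of weight $\eta+\eta'-\alpha$; here we use $n\ge2$. Again the loss is $1$, and all these choices restore $x$. Every other choice has the same weight and outcome in both orders.

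Condition (G1) holds because $\theta_1+\theta_2>0$: open the tables in order, starting from one end.

For (G2), take $p\ge4$ and $n\le N\le2n$, and condition on $G_n$. Let $K_m$ be the number of tables of $G_m$. For a table $i$ of $G_n$, let $\sigma_i(m)$ be its size and $L_i(m)$ the number of tables to its left in $G_m$. Then $\sigma_i(m)-\alpha$ is a $1$-urn, while $\theta_1+\alpha L_i(m)$ and $\theta+\alpha K_m$ are $\alpha$-urns. By Lemma \ref{lem:urn}(ii),
\[
 \Big\|\frac{\sigma_i(N)}N-\frac{\sigma_i(n)}n\Big\|_p\le\frac{C\sigma_i(n)^{1/2}}n,\qquad
 \Big\|\frac{L_i(N)}{N^\alpha}-\frac{L_i(n)}{n^\alpha}\Big\|_p
 +\Big\|\frac{K_N}{N^\alpha}-\frac{K_n}{n^\alpha}\Big\|_p\le\frac{CK_n^{1/2}}{n^\alpha}.
\]
Match each table of $G_n$ with itself in $G_N$. The unmatched mass is at most the sum of the mass differences, and $\sum_i\sigma_i(n)^{1/2}\le(nK_n)^{1/2}$. So the conditional $L^p$-norm of $d_\cJ(G_n,G_N)$ is at most
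\[
 C(K_n/n)^{1/2}+CK_n^{1/2+1/p}n^{-\alpha}.
\]
Lemma \ref{lem:urn}(i) gives $\|K_n\|_p\le Cn^\alpha$, so the first bound in (G2) holds with $\kappa=\min\{\alpha/4,(1-\alpha)/2\}$. In a single down-up move, matching the tables that survive the down step gives distortion at most $3n^{-\alpha}$.

Finally, (G3) follows from \eqref{eq:sampling}, the continuity of $\Lambda_m$, and $d_H\le3d_\cJ$.
\end{proof}

Thus Theorem \ref{thm:general} applies. The first marginals of $\wh\pi$, $\wh Q_n$ and $\wh P_t$ are $\pi$, $Q_n$ and $P_t$. It remains to identify the second coordinate of the limit.

\subsection{Table counts equal diversity at all times}

Number the tables of the growth chain in order of appearance. Without their left-to-right order, they form an $(\alpha,\theta)$ Chinese restaurant. We use these facts from \cite[Chapter 3]{CSP}. The tables have limiting frequencies $p_j$, given by stick-breaking with independent $\Bet(1-\alpha,\theta+j\alpha)$ factors. The ranked frequencies have law $\PD(\alpha,\theta)$, and given these, the customers pick tables independently according to the frequencies. Moreover, $K_n/n^\alpha\to S>0$ a.s., where $S=\Gamma(1-\alpha)\lim_{h\downarrow0}h^\alpha\#\{j\colon p_j>h\}$.

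Table $j+1$ picks its gap with probabilities $(\theta_1,\alpha,\ldots,\alpha,\theta_2)/(\theta+j\alpha)$, whatever the table sizes. So the left-to-right order of the numbered tables is independent of the unordered restaurant.

For $(\beta,f)\in\cJ_1$ and $k\in\mathbb{N}$, set
\[
 N_k(\beta,s):=\#\{(a,b)\in\beta\colon b-a>1/k,\ b\le s\},\qquad
 \Delta_k(\beta,f):=\sup_s\big|\Gamma(1-\alpha)k^{-\alpha}N_k(\beta,s)-f(s)\big|.
\]

\begin{lemma}\label{lem:fixedtime}
For every $p<\infty$ we have $\|\Delta_k(G_\infty)\|_p\le Ck^{-\alpha/3}$.
\end{lemma}

\begin{proof}
We first realize the order by points $V_j\in[0,1]$. Let $a_i:=\theta_i/\alpha$ and $V_1\sim\Bet(a_1,a_2)$, a point mass if one parameter vanishes. Let $\omega_1,\omega_2,\ldots$ be independent uniform variables. Given $V_1,\ldots,V_j$ with minimum $l$ and maximum $r$, set
\[
 V_{j+1}:=\begin{cases}
 l\cdot\Bet(a_1,1)&\text{if }\omega_{j+1}<l,\\
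 \omega_{j+1}&\text{if }l<\omega_{j+1}<r,\\
 1-(1-r)\cdot\Bet(a_2,1)&\text{if }\omega_{j+1}>r,
 \end{cases}
\]
using fresh Beta variables. By induction, given the relative order of $V_1,\ldots,V_j$, their $j+1$ spacings are $\Dir(a_1,1,\ldots,1,a_2)$. Indeed, $\omega_{j+1}$ picks a spacing in proportion to its parameter. Conditioning on this pick raises that parameter by $1$, and $V_{j+1}$ splits it as $(a_1,1)$, $(1,1)$ or $(1,a_2)$. So the $V_j$ are ordered like the tables, and we take them independent of the unordered restaurant.

The events $\{V_{j+1}\ne\omega_{j+1}\}$ are independent, with probabilities $(a_1+a_2)/(a_1+a_2+j-1)$. For a finite non-empty $A\subset\mathbb{N}$, the number of $j\in A$ with $V_j\neq\omega_j$ therefore has $L^p$-norm at most $C(1+\log\#A)$. The Dvoretzky--Kiefer--Wolfowitz inequality for the $\omega_j$ now gives
\begin{equation}\label{eq:DKW}
 \|\Xi_A\|_p\le C(\#A)^{1/2},\qquad\text{where}\quad
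 \Xi_A:=\sup_{v\in[0,1]}\big|\#\{j\in A\colon V_j<v\}-v\,\#A\big|.
\end{equation}
By Borel--Cantelli, the fraction of tables to the left of table $i$ tends to $V_i$. Hence $G_\infty=(\beta,f)$ has blocks of lengths $p_i$ in the order of the $V_i$, with $f=V_iS$ on block $i$ and $f(\infty)=S$.

For any $s$, the blocks that end by $s$ have $V_j\le f(s)/S$, and the others have $V_j\ge f(s)/S$. With $A:=\{j\colon p_j>1/k\}$, which is independent of $(V_j)$, we get
\[
 \Delta_k(G_\infty)\le\Gamma(1-\alpha)k^{-\alpha}(1+\Xi_A)+\big|\Gamma(1-\alpha)k^{-\alpha}\#A-S\big|.
\]
By \eqref{eq:DKW}, it suffices to show that $S$ has all moments and that the last term has $L^p$-norm at most $Ck^{-\alpha/3}$.

Under $\PD(\alpha,0)$ the ranked frequencies are $e_j^{-1/\alpha}/\Sigma$, where the $e_j$ are the arrival times of a unit Poisson process $\Pi$ and $\Sigma:=\sum_je_j^{-1/\alpha}$ is positive $\alpha$-stable. Then $\#A=\Pi((k/\Sigma)^\alpha-)$ and $S=\Gamma(1-\alpha)\Sigma^{-\alpha}$. The variable $1/\Sigma$ has all moments. So does $\sup_x|\Pi(x)-x|/(1+x)^{2/3}$, by Doob's inequality on dyadic ranges. This proves both claims under $\PD(\alpha,0)$. The law $\PD(\alpha,\theta)$ has density proportional to $\Sigma^{-\theta}$ with respect to $\PD(\alpha,0)$ \cite[Proposition 14]{PY}. As $-\theta<\alpha$, this density lies in $L^q$ for some $q>1$, and H\"older's inequality transfers both claims.
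\end{proof}

\begin{proposition}\label{prop:diversity}
Let $((\beta_t,f_t))$ be a limit process from Theorem \ref{thm:general}. Almost surely, $f_t=\Div_{\beta_t}$ for all $t>0$, and also for $t=0$ in the stationary case.
\end{proposition}

\begin{proof}
We claim that if $k\ge2$ and $d_\cJ((\beta,f),(\beta',f'))<1/(k(k+1))$, then
\begin{equation}\label{eq:perturb}
 \Delta_k(\beta',f')\le C\big(\Delta_{k-1}(\beta,f)+\Delta_{k+1}(\beta,f)+f(\infty)/k+k^{-\alpha}\big).
\end{equation}
Take a matching with distortion below $1/(k(k+1))$. Each block of $\beta'$ longer than $1/k$ has a partner longer than $1/(k+1)$. Each block of $\beta$ longer than $1/(k-1)$ has a partner longer than $1/k$. Let $s'$ lie in a block of $\beta'$ longer than $1/k$ and $s$ in its partner, or let $s=s'=\infty$. Then
\[
 N_{k-1}(\beta,s)\le N_k(\beta',s')\le N_{k+1}(\beta,s)\qquad\text{and}\qquad|f(s)-f'(s')|<k^{-2}.
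\]
This gives the required bound at these points $s'$. It extends to all $s'$, because $f'$ is non-negative and monotone, while $N_k(\beta',\cdot)$ vanishes in the first long block and increases by one after each. This proves \eqref{eq:perturb}.

By absolute continuity we may assume that the process is stationary. Let $\eta>0$ be a H\"older exponent for its paths, and fix $T$ and an integer $r>2/\eta$. By Lemma \ref{lem:fixedtime} with large $p$ and Borel--Cantelli, the maximum of $\Delta_{k\pm1}(\beta_t,f_t)$ over $t\in k^{-r}\mathbb{Z}\cap[0,T]$ tends to $0$ a.s. For large $k$, every state visited in $[0,T]$ is within distance less than $1/(k(k+1))$ of the state at such a grid time. Since $f_t(\infty)$ is bounded on $[0,T]$, \eqref{eq:perturb} gives $\sup_{t\le T}\Delta_k(\beta_t,f_t)\to0$. Monotonicity of the block counts extends the limit from $h=1/k$ to $h\downarrow0$.
\end{proof}

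\section{De-Poissonization: independence, ergodicity and reversibility}\label{sec:dePois}

\subsection{The skew product and the transition kernel}

Let $(\beta^y)$ be as in Theorem \ref{thm:main}, with right-continuous natural filtration $(\cF^y)$. Write $Z_y:=\|\beta^y\|$ and $\zeta:=\inf\{y\colon Z_y=0\}$. Extend $\Lambda_m$ to $\IH\setminus\{\emptyset\}$ by scale invariance.

\begin{lemma}\label{lem:generator}
Let $g\colon\cS_m\to\mathbb{C}$, and let $\varphi\colon(0,\infty)\to\mathbb{C}$ be smooth with compact support. With $z=\|\beta\|$, set
\[
 F(\beta):=\varphi(z)\Lambda_mg(\beta),\qquad
 \mathcal{L}F(\beta):=\big(2z\varphi''(z)+2\theta\varphi'(z)\big)\Lambda_mg(\beta)+\frac{2\varphi(z)}{z}\Lambda_mA_mg(\beta),
\]
and let both vanish at $\emptyset$. Then $F(\beta^y)-\int_0^y\mathcal{L}F(\beta^x)\,dx$ is a martingale.
\end{lemma}

\begin{proof}
On $\cS_n$, the Poissonized restaurant has generator $\mathcal{G}=(n+\theta)(\U-I)+n(\D-I)$. Let $h_n:=\D^{n-m}g$. For $n>m$ we have $\D h_{n-1}=h_n$ and, by \eqref{eq:C} and \eqref{eq:intertwine},
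\[
 \U h_{n+1}=\U\D h_n=h_n+\lambda_{n+1}^{-1}\D^{n-m}A_mg .
\]
Define $F_N:=\varphi(n/N)h_n$ on $\cS_n$. For large $N$ the factor $\varphi(n/N)$ vanishes when $n\le m+1$, and we set $F_N=0$ there. Since $\lambda_{n+1}=(n+1)(n+\theta)$,
\[
 \mathcal{G}F_N=\Big[(n+\theta)\big(\varphi(\tfrac{n+1}N)-\varphi(\tfrac nN)\big)
 +n\big(\varphi(\tfrac{n-1}N)-\varphi(\tfrac nN)\big)\Big]h_n
 +\frac{\varphi(\frac{n+1}N)}{n+1}\,\D^{n-m}A_mg .
\]
By Taylor's formula and \eqref{eq:sampling}, both $F_N(\sigma)-F(\sigma/N)$ and $2N\mathcal{G}F_N(\sigma)-\mathcal{L}F(\sigma/N)$ tend to $0$ uniformly over all compositions $\sigma$. The functions $F$ and $\mathcal{L}F$ are bounded and $d_H$-continuous. Choose compositions with $C^N(0)/N\to\beta^0$. By (SW), the martingale property of Dynkin's formula for $F_N(C^N(2Ny))$ passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(i)--(ii)}]
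For squared Bessel processes, $\int_0^\zeta dy/Z_y=\infty$ a.s.; see \cite[pp.~314--315]{GY}. So $\rho$ is a homeomorphism from $[0,\infty)$ to $[0,\zeta)$. Let $\xi_u:=\log Z_{\rho(u)}$. For $r\in\mathbb{R}$ put $\psi(r):=-2r^2+2ir(\theta-1)$, so that $\varphi(z)=z^{ir}$ satisfies $z(2z\varphi''+2\theta\varphi')=\psi(r)\varphi$.

Apply Lemma \ref{lem:generator} to a function $\varphi$ that equals $z^{ir}$ on $[1/k,k]$. Stop the martingale at $\rho(u)$, or earlier if $Z$ leaves $(1/k,k)$. Since $\int_0^{\rho(u)}dy/Z_y=u$, the stopped martingale is bounded by $C(1+u)$, uniformly in $k$. Optional stopping and $k\to\infty$ show that
\[
 e^{ir\xi_u}\Lambda_mg(\ob^u)-\int_0^ue^{ir\xi_v}\,\Lambda_m\big(\psi(r)+2A_m\big)g(\ob^v)\,dv
\]
is an $(\cF^{\rho(u)})$-martingale for every $g$. Hence the row vector $\EE[e^{ir\xi_{s+u}}\Lambda_m(\ob^{s+u},\cdot)\mid\cF^{\rho(s)}]$ solves a linear differential equation in $u$ with the finite matrix $\psi(r)+2A_m$. By Theorem \ref{thm:general}(iii), $\Lambda_me^{2uA_m}=P_{2u}\Lambda_m$. Therefore
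\begin{equation}\label{eq:product}
 \EE\big[e^{ir\xi_{s+u}}\Lambda_mg(\ob^{s+u})\,\big|\,\cF^{\rho(s)}\big]
 =e^{ir\xi_s+u\psi(r)}\cdot P_{2u}\Lambda_mg(\ob^s).
\end{equation}

For bounded continuous $H$ on $\IHo$, the law of large numbers gives $\sum_\sigma\Lambda_m(\beta,\sigma)H(\sigma/m)\to H(\beta)$, boundedly, as $m\to\infty$. So \eqref{eq:product} holds with $H$ in place of $\Lambda_mg$. Thus $(\xi_u,\ob^u)$ is Markov, and its kernel is the product of $P_{2u}$ and the kernel of a Brownian motion with variance $4$ and drift $2(\theta-1)$. This proves (ii). As the initial state is fixed, it also shows that $(\xi_u)$ and $(\ob^u)$ are independent.

Since $\rho(u)=\int_0^ue^{\xi_v}dv$, the path $(Z_y,\,y<\zeta)$ is a function of $(\xi_u)$. If $\theta\ge1$, then $\zeta=\infty$ and (i) follows. Otherwise $\zeta<\infty$ a.s.\ and $\beta^\zeta=\emptyset$. By the strong Markov property, $(Z_{\zeta+y},\,y\ge0)$ is then independent of $\cF^\zeta$, with respect to which both $(\xi_u)$ and $(\ob^u)$ are measurable. This proves (i).
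\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CRP}]
By \eqref{eq:sampling} and the continuity of $\Lambda_n$, Theorem \ref{thm:general} applies with $\nu_n=\Lambda_n(\beta,\cdot)$. Since $\wh P_t((\beta,f),\cdot)$ does not depend on $f$, the first coordinate of the limit is a $d_H$-continuous Markov process with kernels $P_t$ and entrance law $P_t(\beta,\cdot)$. By Theorem \ref{thm:main}(ii) it has the law of $(\ob^{t/2},\,t>0)$. Proposition \ref{prop:diversity} identifies the second coordinate. The stationary case follows in the same way from Theorem \ref{thm:general}(ii).
\end{proof}

\subsection{Convergence to stationarity and time reversal}

Let $q(\beta):=\Lambda_2(\beta,(2))=\sum_{B\in\beta}|B|^2$ and $\bar q:=M_2((2))=(1-\alpha)/(1+\theta)$. Write $Q:=Q_2((2),\cdot)$ and $\nu:=Q-Q_2((1,1),\cdot)$. Then
\begin{equation}\label{eq:level2}
 Q=\pi+(1-\bar q)\nu\qquad\text{and}\qquad\Lambda_2Q_2(\beta,\cdot)=\pi+(q(\beta)-\bar q)\nu .
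\end{equation}
The law $Q$ conditions the first two customers to share a table. So under $Q$ the ranked masses have density $q/\bar q>0$ with respect to $\PD(\alpha,\theta)$. As $q$ is not a.s.\ constant, $\nu\ne0$.

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(iv)}]
Theorem \ref{thm:general} gives stationarity and \eqref{eq:TV}, hence uniqueness. With $\tau$ as in \eqref{eq:ctheta}, as $t\to\infty$,
\[
 e^{\lambda_2t}\PP(R_t=2)=\EE[e^{\lambda_2\tau};\tau\le t]\to c_\theta,\qquad
 e^{\lambda_2t}\PP(R_t\ge3)\le\EE[e^{\lambda_2\tau};\tau>t]\to0.
\]
By \eqref{eq:kernel} and \eqref{eq:level2}, it follows that
\begin{equation}\label{eq:expansion}
 \sup_\beta\big\|e^{\lambda_2t}\big(P_t(\beta,\cdot)-\pi\big)-c_\theta(q(\beta)-\bar q)\nu\big\|_\TV\to0.
\end{equation}
This proves the claim with $c=c_\theta\|\nu\|_\TV$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(iii)}]
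Suppose that $\theta_1=\theta_2=\alpha$, and label the customers by arrival. A given ordered partition of $\{1,\ldots,N\}$ with table sizes $\sigma_1,\ldots,\sigma_k$ has probability $\alpha^k\prod_i(1-\alpha)_{\sigma_i-1}/(\alpha)_N$. This is invariant under relabelling. Deleting customer $N$ is therefore equivalent to deleting a uniform customer, and Lemma \ref{lem:reversible} applies.

Conversely, suppose that $\pi(d\beta)P_t(\beta,d\beta')$ is symmetric for all $t$. By \eqref{eq:expansion}, so is $\mu\otimes\nu$, where $\mu:=(q-\bar q)\pi\ne0$. Hence $\nu$ is a multiple of $\mu$. By \eqref{eq:level2}, $Q$ then has a $\pi$-density that depends only on the ranked masses $x=(x_1,x_2,\ldots)$. So any given event has the same conditional probability given $x$ under $\pi$ and under $Q$, for $\PD(\alpha,\theta)$-a.e.\ $x$.

Under $\pi$, given $x$, the blocks appear in size-biased order. Under $Q$, the first block is chosen with probabilities proportional to $x_i^2$, and the others follow in size-biased order. In both cases they are placed by the same independent gap rule. By stick-breaking, $\PD(\alpha,\theta)$ charges every $\ell^1$-neighbourhood of a finitely supported ranked probability vector. We may therefore let $x$ tend to such a vector within any set of full measure.

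Let $x\to(\frac23,\frac13,0,\ldots)$. The probability that the largest block lies to the left of the second largest tends to
\[
 \frac{w\theta_2+(1-w)\theta_1}{\theta_1+\theta_2},
\]
where $w$ is the limiting probability that the largest block appears first. We have $w=\frac23$ under $\pi$ and $w=\frac45$ under $Q$. Hence $\theta_1=\theta_2$.

Now let $x\to(\frac12,\frac14,\frac14,0,\ldots)$. The probability that the largest block lies between the next two tends to
\[
 \frac{w\alpha+(1-w)\theta_1}{2\theta_1+\alpha},
\]
where $w$ is now the limiting probability that it appears third. We have $w=\frac12\cdot\frac13$ under $\pi$ and $w=\frac13\cdot\frac13$ under $Q$. Hence $\theta_1=\alpha$.
\end{proof}

\section{Down-up chains on trees: convergence in the GHP topology}\label{sec:trees}

Now $\cS_n$ is the set of trees with $n$ leaves, binary if $\gamma=\alpha$. The kernels $\U$ and $\D$ are the alpha-gamma steps, $\theta=-\alpha$, and $E=\mathbb{T}$. We use the GHP metric in the form
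\[
 d(T,T')=\inf_{\mathcal{R},\nu}\max\big\{\tfrac12\mathrm{dis}(\mathcal{R}),\ 1-\nu(\mathcal{R})\big\}.
\]
Here $\mathcal{R}$ ranges over correspondences that pair the roots, $\mathrm{dis}(\mathcal{R})$ is the supremum of the discrepancies between corresponding distances, and $\nu$ ranges over couplings of the two measures. This metric is complete and separable; see \cite[Section 6]{Miermont} and \cite[Section 2]{ABGM}.

\subsection{Commutation and growth}

\begin{lemma}\label{lem:treeC}
The alpha-gamma steps satisfy \eqref{eq:C} and \textup{(G1)}.
\end{lemma}

\begin{proof}
We check \eqref{eq:local} for a leaf $i$ with parent $v$. If $v$ has at least three children, deleting $i$ removes an edge of weight $1-\alpha$ and lowers the weight of $v$ by $\alpha$. If $v$ has two children, let $w$ be the weight of the edge to the other child. Then $v$ and its three edges have total weight $(\alpha-\gamma)+(1-\alpha)+\gamma+w=1+w$, and deleting $i$ replaces them by one edge of weight $w$. In both cases the loss is $1$, and adding at any of the sites just mentioned restores $x$. Every other site has the same weight and outcome in both orders.

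All edges have positive weight, and so do all branch points if $\gamma<\alpha$. This gives (G1).
\end{proof}

We realize the growth chain with increasing vertex sets. Let $d_m$ be the graph distance and $H_m$ the height of $G_m$. Note that $G_m$ has at most $2m$ vertices. The growth rule provides three kinds of urn, each with $\theta=-\alpha$.
\begin{enumerate}[label=(\alph*)]
\item The total weight of the edges on the path between two fixed vertices $u,v$ is a $\gamma$-urn. It differs from $\gamma d_m(u,v)$ by at most $2$.
\item Fix a set of sites at some time. The total weight of the part of the tree that these sites develop into is a $1$-urn. It jumps exactly when that part gains a leaf.
\item The weight of a fixed branch point is an $\alpha$-urn.
\end{enumerate}

\begin{proposition}\label{prop:treeG2}
Condition \textup{(G2)} holds with $\kappa=\gamma/4$.
\end{proposition}

\begin{proof}
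Two trees related by a down-up move arise by adding a leaf to the same tree. Each of their vertices is within two steps of a vertex of that tree, distances between common vertices differ by at most $1$, and $n-1$ leaves are shared. This gives the second bound in (G2). For the first, take $p\ge8/\gamma$ and $n\le N\le2n$.

\emph{Step 1: distances.} Let
\[
 \delta:=\max_{u,v\in G_n}\big|N^{-\gamma}d_N(u,v)-n^{-\gamma}d_n(u,v)\big|.
\]
The maximum is over at most $4n^2$ pairs. By (a) and Lemma \ref{lem:urn}(ii), the conditional $L^p$-norm of $\delta$ given $G_n$ is at most $Cn^{2/p-\gamma}H_n^{1/2}$.

Consider the edges of $G_n$, and also the edge to each later leaf at the time when it is attached. Up to time $N$ there are at most $3n$ of these. Let $Y$ be the largest number of new leaves that any one of them produces by time $N$. By (b) and Lemma \ref{lem:urn}(i), each of these numbers has bounded $p$th moment, so $\|Y\|_p\le Cn^{1/p}$.

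The \emph{cell} of a non-root vertex $v$ of $G_n$ consists of $v$ and the edge to its parent. Define $\phi\colon G_N\to G_n$ on vertices as the identity on $G_n$, and by $\phi(x)=v$ if $x$ grew from the cell of $v$. A new vertex grew either from an edge of $G_n$ or from a leaf edge attached directly to a branch point of $G_n$. Hence
\begin{equation}\label{eq:phi}
 d_N(x,\phi(x))\le2Y+1\qquad\text{for all }x\in G_N.
\end{equation}
In particular, $N^{-\gamma}H_N\le n^{-\gamma}H_n+\delta+n^{-\gamma}(2Y+1)$. For $h_n:=\|n^{-\gamma}H_n\|_p$ this gives
\[
 1+h_N\le1+h_n+Cn^{2/p-\gamma/2}h_n^{1/2}+Cn^{1/p-\gamma}\le(1+h_n)(1+Cn^{-\gamma/4}).
\]
Iterating along powers of $2$ shows that $\sup_nh_n<\infty$. Consequently,
\begin{equation}\label{eq:deltaY}
 \|\delta\|_p+n^{-\gamma}\|2Y+1\|_p\le Cn^{-\gamma/4}.
\end{equation}

\emph{Step 2: masses.} Condition on $G_n$ and let $r:=\lceil n^{\gamma/2}\rceil$. Sort the non-root vertices of $G_n$ by height modulo $r$. Let $\cB$ consist of a smallest class together with the child of the root, so that $\#\cB\le3n/r$. Assign each non-root vertex to its nearest ancestor in $\cB$, possibly itself. This cuts the non-root vertices into \emph{pieces} of diameter at most $2r$, indexed by $b\in\cB$.

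Let $\ell_b$ be the number of leaves of $G_n$ in piece $b$, and $w_b$ the total weight of its cells. The cells of a vertex and of all its descendants have total weight equal to the number of leaves among them, minus $\alpha$. So $w_b=\ell_b-\alpha+\alpha k_b$, where $k_b$ counts the vertices of $\cB$ whose parent is in piece $b$. Thus $\sum_b|w_b-\ell_b|\le2\#\cB$.

Let $\ell'_b$ be the number of leaves of $G_N$ that $\phi$ maps into piece $b$. By (b), $w_b+\ell'_b-\ell_b$ is the value at time $N$ of a $1$-urn started from $w_b$ at time $n$. Lemma \ref{lem:urn}(ii), the Cauchy--Schwarz inequality and $\sum_bw_b=n-\alpha$ give
\begin{equation}\label{eq:masses}
 \Big\|\sum_{b\in\cB}\Big|\frac{\ell'_b}N-\frac{\ell_b}n\Big|\,\Big\|_p
 \le\frac Cn\Big(\#\cB+\sum_{b\in\cB}(1+w_b)^{1/2}\Big)
 \le C\Big(\frac{\#\cB}n\Big)^{1/2}\le Cn^{-\gamma/4}.
\end{equation}

\emph{Step 3: conclusion.} The set $\mathcal{R}:=\{(x,v)\colon d_n(\phi(x),v)\le2r\}$ is a correspondence between the vertex sets of $G_N$ and $G_n$ that pairs the roots. By \eqref{eq:phi}, its distortion after rescaling is at most $\delta+n^{-\gamma}(4Y+2+4r)$. The leaf measures can be coupled so that $\phi(x)$ and $v$ lie in the same piece, except with probability at most the sum in \eqref{eq:masses}. Filling in the edges changes the GHP distance by at most $Cn^{-\gamma}$. The claim follows from \eqref{eq:deltaY} and \eqref{eq:masses}.
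\end{proof}

\subsection{Sampled shapes and the transition kernel}

Let $T\in\mathbb{T}$ have root $o$ and metric $d_T$, and sample independent points $z_1,\ldots,z_m$ from its measure. For $i\ne j$, the height of the last common ancestor of $z_i$ and $z_j$ is
\[
 h(i,j):=\tfrac12\big(d_T(o,z_i)+d_T(o,z_j)-d_T(z_i,z_j)\big).
\]
For each $s\ge0$, the relation ``$i=j$ or $h(i,j)\ge s$'' is an equivalence on $\{1,\ldots,m\}$. As $s$ varies, its classes form a tree under inclusion, whose leaves are the singletons. Attach a root below the full set and forget the labels. Let $\Lambda_m(T,\cdot)$ be the law of this \emph{shape}. Exchangeability gives $\Lambda_{m+1}\D=\Lambda_m$. We take $E_0=\mathbb{T}$ if $\gamma<\alpha$. If $\gamma=\alpha$, we let $E_0$ be the Borel set of trees whose sampled shapes are a.s.\ binary.

The kernels $\Lambda_m$ are not GHP-continuous, since short edges can collapse. We show that this does not happen along the growth chain.

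\begin{proposition}\label{prop:treeG3}
Condition \textup{(G3)} holds.
\end{proposition}

\begin{proof}
Write $h_N(i,j)$ for the heights sampled from $\iota(G_N)$. We first prove that
\begin{equation}\label{eq:noshort}
 \lim_{\varepsilon\downarrow0}\limsup_{N\to\infty}\PP\big(0<|h_N(1,2)-h_N(1,3)|\le\varepsilon\big)=0.
\end{equation}
Condition on $G_n$, with site weights $w_s$. The sites from which the later leaves descend form a P\'olya sequence, which is exchangeable. So, as $N\to\infty$, two uniform leaves of $G_N$ descend from sites $s,s'$ with limiting probability
\[
 \frac{w_s(w_{s'}+\cf\{s=s'\})}{(n-\alpha)(n+1-\alpha)}.
\]
Their last common ancestor is a vertex of $G_n$, unless $s=s'$ or one of the sites is an edge on the path from the root to the other. These exceptions have limiting probability at most
\[
 \frac{1+\max_sw_s+2H_n}{n+1-\alpha}.
\]
We know that $\EE H_n\le Cn^\gamma$. By (c) and Lemma \ref{lem:urn}(i), $\EE\max_sw_s\le Cn^{\alpha+1/p}$ for every $p\ge2$. So the mean of this bound tends to $0$ as $n\to\infty$.

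The last common ancestors of $z_1,z_2$ and of $z_1,z_3$ both lie on the path from the root to $z_1$. Hence $|h_N(1,2)-h_N(1,3)|$ is their rescaled distance. If both belong to $G_n$, it is either zero or at least $\min_{u\ne v\in G_n}N^{-\gamma}d_N(u,v)$. For fixed $n$, the reciprocals of these minima are tight, by (a) and Lemma \ref{lem:urn}(iii). Letting $N\to\infty$, then $\varepsilon\to0$, then $n\to\infty$ proves \eqref{eq:noshort}.

The classes containing $i$ are $\{i\}$ and the sets $\{i\}\cup\{k\ne i\colon h(i,k)\ge h(i,j)\}$, $j\ne i$. So the indicator of a given shape $x$ is a polynomial in the variables $\cf_{[0,\infty)}(h(i,k)-h(i,j))$, for distinct $i,j,k$. Replace $\cf_{[0,\infty)}$ by a continuous $[0,1]$-valued function that differs from it only on $(-\varepsilon,0)$, and take the sampling expectation. This defines a GHP-continuous function $\Lambda^\varepsilon(T)$, which tends to $\Lambda_m(T,x)$ as $\varepsilon\downarrow0$ for every $T$. By \eqref{eq:noshort} and exchangeability,
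\[
 \lim_{\varepsilon\downarrow0}\limsup_{N\to\infty}\EE\big|\Lambda^\varepsilon(\iota(G_N))-\Lambda_m(\iota(G_N),x)\big|=0.
\]
Since $\iota(G_N)\to G_\infty$ a.s., we conclude that $\Lambda_m(\iota(G_N),x)\to\Lambda_m(G_\infty,x)$ in probability. As in \eqref{eq:sampling}, $\Lambda_m(\iota(G_N),x)$ is within $m^2/N$ of $\D^{N-m}(G_N,x)$. This proves the convergence in (G3). Applied to non-binary shapes $x$, it also shows that $G_\infty\in E_0$ a.s.\ when $\gamma=\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trees}]
By Lemma \ref{lem:treeC} and Propositions \ref{prop:treeG2} and \ref{prop:treeG3}, Theorem \ref{thm:general} applies. It gives every assertion except reversibility. If $\gamma=1-\alpha$, all edges have weight $1-\alpha$, and a branch point with $k$ children has weight $k\alpha-1$. Label the leaves by arrival. A labelled tree with $N$ leaves, whose branch points $v$ have $k_v$ children, then has probability
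\[
 \frac{1}{(1-\alpha)_{N-1}}\prod_v\Big((1-\alpha)\prod_{k=2}^{k_v-1}(k\alpha-1)\Big).
\]
This does not depend on the labels, so Lemma \ref{lem:reversible} applies.
\end{proof}

\end{document}
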